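# Pseudoconvex neighborhoods force unitary linearization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koike and Takakura proved that a compact hypersurface with a basis of pseudoconvex neighborhoods has a holomorphic tubular neighborhood, provided it is a holomorphic retract and its normal bundle is unitary flat. We extend this to every codimension and weaken flatness to nonnegativity of the degree. For Kähler submanifolds we also remove the retraction and obtain linearization in the normal directions. As an application we prove a conjecture of Koike and Ogawa on semipositive divisors in noncompact surfaces.

## 1. Results

Let $Y$ be a connected compact complex submanifold of dimension $m\ge1$ and codimension $r\ge1$ in a complex manifold $X$. Put $n=m+r$, and let $N$ be the normal bundle. Degrees are taken with respect to any fixed Gauduchon metric on $Y$, for example a Kähler metric. Consider two properties.

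**(P)** $Y$ has a fundamental system of locally pseudoconvex neighborhoods. No boundary regularity is required.

**(L)** $Y$ is defined by local holomorphic submersions $u^{(j)}$ to $\mathbb C^r$ with $u^{(j)}=T_{jl}u^{(l)}$ on overlaps, where $T_{jl}\in U(r)$ is locally constant.

For $r=1$, (L) says that $\mathcal O_X(Y)$ is unitary flat near $Y$. This is Ueda's class $(\beta)$.

**Previous results.** Ueda [U] proved (L) for curves in surfaces when all formal obstructions vanish and $N$ is torsion or Diophantine. Koike [K1] extended this theory to higher codimension. Chen, Filip, Sun, Tosatti and Zhang [CFSTZ] proved (L) for anticanonical curves with $Y^2=0$.

The best result I know that deduces (L) from (P) is due to Koike and Takakura [KT]. They show that (P) is equivalent to the existence of a holomorphic tubular neighborhood under three assumptions: $r=1$, $N$ is unitary flat, and a neighborhood of $Y$ retracts holomorphically onto $Y$.

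**Theorem.**

1. *If (P) holds, then $\det N^*$ is pseudoeffective. In particular $\deg N\le0$.*
2. *Suppose a neighborhood of $Y$ has a holomorphic retraction $\pi$ onto $Y$, and $\deg N\ge0$. Then (P) and (L) are equivalent. When they hold, $N$ is unitary flat, and a neighborhood of $Y$ is biholomorphic to a ball bundle in $N$ by a map carrying $Y$ to the zero section and $\pi$ to the projection.*
3. *Suppose $Y$ is Kähler and $\deg N\ge0$. Then (P) and (L) are equivalent.*

Part 2 contains [KT, Theorem 1.1] and removes its first two assumptions. Part 3 removes all three, and $X$ need not be Kähler. One cannot expect a tubular neighborhood in part 3, since a fiber of a non-isotrivial smooth family of curves satisfies (P). I do not know whether (P) and $\deg N\geq0$ imply (L) when $Y$ is neither Kähler nor a retract.

**Corollary A.** *A smooth connected compact curve in any complex surface satisfies (P) if and only if $Y^2<0$ or it is of class $(\beta)$. In particular, no curve of Ueda's class $(\gamma)$ satisfies (P).*

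This follows from parts 1 and 3, together with Grauert's theorem [G] that negative curves have small strongly pseudoconvex neighborhoods.

**Corollary B.** *Let $Y$ be a smooth connected compact Kähler hypersurface with $\deg N=0$ in any complex manifold $X$. Then $\mathcal O_X(Y)$ has a smooth metric of semipositive curvature if and only if it is unitary flat near $Y$.*

Koike proved this for compact Kähler $X$. For noncompact Kähler $X$ he obtained an alternative between flatness and the existence of nearby families of compact hypersurfaces [K2, Theorems 1.1 and 1.3]. The statement for noncompact surfaces was conjectured in [KO]; see the remark after [CFSTZ, Proposition 2.1].

The implication (L) $\Rightarrow$ (P) is immediate: the functions $|u^{(j)}|^2$ glue to a plurisubharmonic (psh) function vanishing exactly on $Y$. **Sections 3–7 assume (P).**

Sections 3 and 4 develop the method of [KT]. They use Guan and Zhou's derivation [GZ] of Berndtsson's theorem [B] from sharp extension, and Bergman's representative coordinates. Sections 5–7 use a different method: we represent residue currents along $Y$ by conjugates of closed holomorphic $r$-forms, and show that ratios of these forms linearize $Y$. The model for this representation is harmonic theory on pseudoconvex Kähler manifolds, as in Takegoshi [T].

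## 2. Preliminaries

Besides standard facts from [D], we use three results.

**(OT)** [Bl, GZ] Let $\Delta$ be a Euclidean ball with center $y$, and let $D\subset\Delta\times\mathbb C^r$ be bounded, open and pseudoconvex. Every $L^2$ holomorphic function $f$ on the fiber $D_y$ has a holomorphic extension $\tilde f$ with $\int_D|\tilde f|^2\le\operatorname{vol}(\Delta)\int_{D_y}|f|^2$.

**(H1)** [D, Chapter VIII] Let $\varphi$ be smooth and psh on a pseudoconvex open set in $\mathbb C^n$. Suppose the $q$ smallest eigenvalues of $i\partial\bar\partial\varphi$ have sum at least $\lambda>0$. Then every $\bar\partial$-closed $(n,q)$-form $f\in L^2(e^{-\varphi})$ equals $\bar\partial v$ with $\|v\|_\varphi^2\le\lambda^{-1}\|f\|_\varphi^2$.

**(H2)** [H] On a smoothly bounded relatively compact domain in a Hermitian manifold, the elements of $\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\bar\partial^*$ that are smooth up to the boundary are dense for the graph norm.

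### Plurisubharmonic Hermitian forms

A *psh form* on a holomorphic vector bundle $E$ is a measurable family $H$ of semipositive Hermitian forms such that $H(s):=H(s,s)$ agrees a.e. with a psh function for every local holomorphic section $s$. Parts (a) and (b) below are known from work of Raufi and Cao–Păun; see [HPS].

**Lemma 1.** *Let $H$ be a psh form on $E$ over a connected manifold.*

*(a) After a change on a null set, $\log H$ is psh on the total space and $\log\det H$ is psh in holomorphic frames. Either may be identically $-\infty$.*

*(b) If $\log\det H$ is pluriharmonic, then $H$ is a smooth flat metric.*

*(c) There is a saturated coherent subsheaf of $E$ whose fiber at a.e. $z$ is $\ker H_z$.*

*Proof.* (a) In a local frame put $H_\delta=H*\rho_\delta+\delta I$, with $\rho_\delta$ a radial mollifier. These are smooth positive definite psh forms, that is, metrics of seminegative Griffiths curvature. The assertions hold for them, and they decrease to $H$ a.e.

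(b) Here $H$ and $H^{-1}$ are locally bounded. Bounded psh functions lie in $W^{1,2}_{\rm loc}$, so $H_\delta^{-1}\partial H_\delta\to H^{-1}\partial H$ in $L^1_{\rm loc}$. The curvature of $H_\delta$ is seminegative and its trace tends weakly to zero, so it tends to zero in $L^1_{\rm loc}$. Thus $H^{-1}\partial H$ is holomorphic, which makes $H$ smooth and flat.

(c) Assume $H\not\equiv0$ and let $q=\operatorname{rank}E$. The non-integrability locus $Z\subset E$ of $H^{-q}$ is an analytic cone, by coherence of multiplier ideals. Skoda's integrability theorem gives $Z\subset\{H=0\}$. On the other hand, $H_z^{-q}$ is not integrable on $E_z$ near any point of $\ker H_z$. By Fubini, $Z_z=\ker H_z$ for a.e. $z$.

The sections of $E^*$ vanishing on $Z$ form a coherent sheaf, the direct image of $\mathcal I_{\mathbb P(Z)}(1)$. By generic base change and generic reducedness, its general fiber is the annihilator of $Z_z$. Take the annihilator of this sheaf. ∎

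Consequently, a line bundle on $Y$ with a nonzero psh form has degree $\le0$, and equality forces the form to be a flat metric.

### Residue currents

A *chart* is a product of balls $V=U\times B$, with coordinates $(z,w)$ defined near $\overline V$ in which $Y=\{w=0\}$. Write $\pi(z,w)=z$ and $dw=dw_1\wedge\dots\wedge dw_r$.

We use finitely many charts at a time, and only neighborhoods of $Y$ whose closures miss each $\overline U\times\partial B$. For a test form $\phi$ on $U$, the form $\pi^*\phi$ extends smoothly by zero to such a neighborhood.

Let $\mathcal R_k$ be the sheaf on $Y$ of $\bar\partial$-closed $(0,r)$-currents on $X$ annihilated by $\overline{\mathcal I}_Y$ and $\mathcal I_Y^{k+1}$. These are Coleff–Herrera currents. Put $\mathcal R=\bigcup_k\mathcal R_k$. Such currents are also annihilated by each $d\bar w_j$. So in a chart they are exactly the sums
$$e=\sum_{|\gamma|\le k}c_\gamma(z)e^\gamma,\qquad e^\gamma=\kappa\,(-\partial_w)^\gamma\delta_0(w)\,d\bar w,$$
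with $c_\gamma$ holomorphic. The constant $\kappa$ is chosen so that $dw\wedge e^0=[Y]$. We have
$$w_je^\gamma=\gamma_je^{\gamma-1_j},\qquad \partial e^\gamma=-\sum_jdw_j\wedge e^{\gamma+1_j}.\tag{1}$$
Taking the terms of top order gives a canonical *symbol* isomorphism
$$\mathcal R_k/\mathcal R_{k-1}\cong\mathcal O_Y(G_k),\qquad G_k:=S^kN\otimes\det N.$$

If a holomorphic $r$-form $\tau$ restricts to $f\,dw$ on $\pi^{-1}(z)$, put $e_z(\tau)=\sum c_\gamma(z)\partial_w^\gamma f(0)$. For test forms $\phi$ of top degree on $U$,
$$\int\tau\wedge e\wedge\pi^*\phi=\int_Ue_z(\tau)\,\phi.\tag{2}$$
This pairing depends only on $\pi$. It identifies $\mathcal R_k|_U$ with the dual of the bundle of $k$-jets of fiberwise $r$-forms.

The following observation is immediate from this duality.

**(∗)** Let $e_0,\dots,e_r$ be a frame of $\mathcal R_1$ with $e_0\in\mathcal R_0$. Suppose holomorphic functions $f_0,\dots,f_r$ satisfy $(e_a)_z(f_b\,dw)=\delta_{ab}$. Then $f_0$ has no zeros on $Y$, and $u=(f_1/f_0,\dots,f_r/f_0)$ is a local submersion defining $Y$.

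## 3. The normal bundle

Let $\Omega$ be a small locally pseudoconvex neighborhood of $Y$, with fibers $\Omega_z$ in a chart. Define a Hermitian metric on $\mathcal R_k|_U$ by
$$\|e\|_z=\sup\Big\{|e_z(f\,dw)|: f\in\mathcal O(\Omega_z),\ \int_{\Omega_z}|f|^2\le1\Big\}.$$
Let $\tilde f$ be holomorphic on $\Omega\cap\pi^{-1}(\Delta)$, where $\Delta$ is a ball centered at $y$. The mean value property and Cauchy–Schwarz give
$$|e_y(\tilde f\,dw)|^2\le\Big(\frac1{\operatorname{vol}\Delta}\int_\Delta\|e\|_z^2\Big)\Big(\frac1{\operatorname{vol}\Delta}\int_{\Omega\cap\pi^{-1}(\Delta)}|\tilde f|^2\Big).\tag{3}$$
Applying (3) and (OT) over discs in complex lines gives the submean inequality for $\|e\|_z^2$. This function is upper semicontinuous by Montel's theorem and Fatou's lemma. Hence $\|e\|_z^2$ is psh.

Now let $\Omega_\nu$ be locally pseudoconvex neighborhoods shrinking to $Y$, and let $k\in\{0,1\}$. In a chart, a section $s$ of $G_k$ has a unique lift $\hat s=\sum_{|\gamma|=k}c_\gamma e^\gamma$. Put $H_\nu(s)=\|\hat s\|^2$, computed with $\Omega_\nu$. We show that the dependence on the chart disappears in the limit.

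**Lemma 2.** *Let $H_\nu,H'_\nu$ come from two charts. Let $s$ be a holomorphic section of $G_k$ on a connected open set $A\Subset U\cap U'$. Then, locally uniformly on $A$,*
$$H'_\nu(s)\le(1+o(1))\sup_AH_\nu(s).$$

*Proof.* Assume $s\not\equiv0$ and put $M_\nu=\sup_AH_\nu(s)$. If $k=1$, testing $\hat s$ on $w_jf\,dw$ gives $|c_{1_j}|^2\|e^0\|^2\le o(1)M_\nu$. Apply the maximum principle to $\|e^0\|^2$ on small discs whose boundaries avoid the zeros of $s$. This gives
$$\|e^0\|^2\le o(1)M_\nu\quad\text{locally uniformly on }A\qquad(k=1).\tag{4}$$

Changing base coordinates does not affect $H'_\nu$, so assume $z'=z$ on $Y$. Fix a ball $\Delta\Subset A$ with center $y$. Extend by (OT) a function of norm one that is extremal for $H'_\nu(s)(y)$. This gives $f'$ on $\Omega_\nu\cap\{z'\in\Delta\}$ with $\int|f'|^2\le\operatorname{vol}\Delta$. Write
$$f'\,dz'\wedge dw'=f\,dz\wedge dw.$$
Since $z'-z=O(|w|)$, the domain of $f$ contains $\Omega_\nu\cap\{z\in\Delta_\nu\}$, for concentric balls $\Delta_\nu\subset\Delta$ whose radii tend to that of $\Delta$. By (3),
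$$|\hat s_y(f\,dw)|^2\le(1+o(1))M_\nu.$$

For $k=0$ we have $\hat s'_y(f'dw')=\hat s_y(f\,dw)$. For $k=1$ the chain rule bounds their difference by $C(|f(y,0)|+|\partial_zf(y,0)|)$. By Cauchy's estimates this is at most
$$C\|f(\cdot,0)\|_{L^2(\Delta_\nu)}\le C'\sup_\Delta\|e^0\|,$$
which is $o(M_\nu^{1/2})$ by (4). All estimates are locally uniform in $y$. ∎

**Lemma 3.** *Every nonzero coherent subsheaf $S$ of $G_0$ or $G_1$ has a nonzero psh form on its locally free locus.*

*Proof.* Choose finitely many charts and sets $U_j^0\Subset U_j$ covering $Y$, with $S$ generated over $U_j$ by finitely many sections $s_{ja}$. Put
$$C_\nu=\max_{j,a}\sup_{U_j^0}H^j_\nu(s_{ja})>0.$$
For every local section $s$ of $S$, the functions $H^j_\nu(s)/C_\nu$ are locally uniformly bounded on $U_j^0$. By Lemma 2, the same holds on all of $U_j$.

Use compactness of psh functions and polarization on the generators. Along a subsequence, $H^j_\nu(s)/C_\nu$ then converges in $L^1_{\rm loc}$ to a psh function $H^j(s)$, for all $j$ and $s$.

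Lemma 2 and Hartogs' lemma give $H^l(s)\le\sup_{\overline A}H^j(s)$ on every small ball $A$ in an overlap. Shrinking $A$ and using upper semicontinuity gives $H^l(s)\le H^j(s)$. By symmetry the limits glue. If they all vanished, Hartogs' lemma would contradict the definition of $C_\nu$. ∎

Taking $S=G_0=\det N$ **proves part 1 of the Theorem.**

**Proposition 4.** *Suppose $\deg N\ge0$. Then $G_0$ is unitary flat. For every holomorphic subbundle $G'\subsetneq G_1$, some unitary flat bundle has a nonzero holomorphic map to $G_1/G'$.*

*Proof.* The first assertion follows from Lemma 3. It gives $\deg G_1=0$.

Apply Lemmas 3 and 1(c) repeatedly, passing each time to the kernel of the psh form. Each kernel is defined outside an analytic set of codimension at least two. It extends to a saturated subsheaf of $G_1$, by Levi's extension theorem applied to the ratios of its Plücker coordinates. We obtain
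$$G_1=S_0\supsetneq S_1\supsetneq\dots\supsetneq S_t=0.$$

Outside codimension two, each $S_j/S_{j+1}$ is a bundle with an a.e. positive definite psh form $H$. The psh functions $\log\det H$ extend across codimension two, so each quotient has degree $\le0$. The degrees sum to zero. Hence these functions are pluriharmonic, and the quotients are unitary flat outside codimension two by Lemma 1(b).

Take the last $j$ with $S_j\not\subset G'$. The map $S_j/S_{j+1}\to G_1/G'$ is nonzero. Removing an analytic set of codimension two does not change $\pi_1(Y)$, so the flat bundle extends to $Y$. The map extends by Hartogs' theorem. ∎

## 4. Proof of part 2

Use charts whose projection is the retraction $\pi$, and fix a small locally pseudoconvex $\Omega$. Each $\mathcal R_k$ is now a vector bundle on $Y$ with a global positive definite psh form $\|\cdot\|^2$. Its degree is a positive multiple of $\deg N\ge0$. By Lemma 1, this form is a flat metric.

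The inclusions $\mathcal R_0\subset\mathcal R_1\subset\cdots$ are isometric. All curvatures vanish, so the second fundamental forms vanish. Thus parallel sections remain parallel under these inclusions.

Take a local parallel orthonormal frame $e_0,\dots,e_r$ of $\mathcal R_1$ with $e_0\in\mathcal R_0$. Let $f_a(z,\cdot)\,dw$ be the Riesz representative of $(e_a)_z$ in the Bergman space of $\Omega_z$. Then
$$\partial_w^\gamma f_a(z,0)=\langle e^\gamma,e_a\rangle_z,$$
which is holomorphic in $z$ because $e_a$ is parallel. Each $f_a(z,\cdot)$ has norm one, so its Taylor series in $w$ converges locally uniformly in $(z,w)$ near $Y$. Hence $f_a$ is holomorphic there.

Now (∗) gives defining submersions $u$. Two choices of frame differ by a constant element of $U(1)\times U(r)$, so these submersions satisfy (L). Their differentials identify $N$ with the flat bundle defined by the $T_{jl}$. The maps $(\pi,u)$ glue to the required biholomorphism near $Y$. ∎

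## 5. Estimates on thin neighborhoods

From now on $Y$ has a Kähler form $\omega_Y$.

Let $p$ be the projection of a smooth tubular neighborhood given by the normal exponential map of a Hermitian metric. Its differential is complex linear at points of $Y$. We extend unitary flat bundles from $Y$ by $p^*$.

Fix finitely many charts $V_j$ inside this neighborhood that cover $Y$. Fix a smaller tubular neighborhood $W$, and real functions $\chi_j\in C_c^\infty(V_j)$ with $\sum\chi_j^2=1$ on $W$. Put
$$\tilde\omega=p^*\omega_Y+i\partial\bar\partial\sum_j\chi_j^2|w^{(j)}|^2,\qquad\omega=\tilde\omega^{1,1},\qquad\Psi=\frac{\tilde\omega^{m-1}}{(m-1)!}.$$
The form $\tilde\omega$ is closed, and at points of $Y$ it is positive of type $(1,1)$. Shrink $W$ so that, on $\overline W$, $\omega$ is a Hermitian metric and $\Psi^{m-1,m-1}$ lies in the interior of the strongly positive cone. Norms and the contraction $\Lambda$ refer to $\omega$.

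Let $\Omega\Subset W$ be a locally pseudoconvex neighborhood of $Y$ lying within distance $\varepsilon$ of $Y$, with $\varepsilon$ small. Forms may take values in any unitary flat bundle. **In this section, the constants $C$ and the required smallness of $\varepsilon$ depend neither on $\Omega$ nor on the flat bundle.**

For $(r+1)$-forms define the Hermitian pairing
$$Q(\xi,\zeta)=i^{(r+1)^2}\int\bar\zeta\wedge\xi\wedge\Psi,\qquad Q(\xi)=Q(\xi,\xi).$$
Let $\xi=\xi'+\xi''$, with $\xi'$ of type $(1,r)$ and $\xi''$ of type $(0,r+1)$. Since $\tilde\omega-\omega=O(\varepsilon)$, the pointwise Hodge–Riemann relations give
$$Q(\xi)=\|\xi''\|^2+\|\Lambda\xi'\|^2-\|\xi'\|^2+O(\varepsilon)\|\xi\|^2,\qquad|Q(\xi',\xi'')|\le C\varepsilon\|\xi'\|\|\xi''\|.\tag{5}$$

Let $\bar\partial_c$ be the $L^2$ closure of $\bar\partial$ on test forms. Its Hilbert adjoint $\vartheta$ is the formal adjoint with maximal domain. On $(0,r)$-forms, $\Lambda\partial$ is a nonzero constant multiple of $\vartheta$ plus a bounded operator of order zero.

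**Lemma 5.** *Let $\eta\in\operatorname{Dom}\bar\partial_c$ be a $(0,r)$-form on $\Omega$ with $\Lambda\partial\eta\in L^2$. Then $\partial\eta\in L^2$ and $Q(d\eta)\ge0$. Consequently, by (5),*
$$\|\partial\eta\|\le C(\|\bar\partial\eta\|+\|\Lambda\partial\eta\|).\tag{6}$$

*Proof.* We first prove the statement on two kinds of open sets $D\subset\Omega$.

*Step 1: $D=\{\rho<0\}$ is smoothly bounded and pseudoconvex.* Suppose $\eta$ is smooth up to the boundary. The boundary condition says that $\bar\eta=\partial\rho\wedge g+\rho g'$ near $\partial D$, for some smooth forms $g,g'$. Since $d\Psi=0$, Stokes' theorem gives
$$Q(d\eta)=i^{(r+1)^2}\int_{\partial D}\partial\rho\wedge g\wedge\partial\bar\partial\rho\wedge\bar g\wedge\Psi.$$
Wedging the integrand on the left with $d\rho$ gives
$$(i\partial\rho\wedge\bar\partial\rho)\wedge(i\partial\bar\partial\rho)\wedge(i^{(r-1)^2}g\wedge\bar g)\wedge\Psi.$$
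This is nonnegative by pseudoconvexity and strong positivity of $\Psi^{m-1,m-1}$.

The conjugate Hodge star identifies $\operatorname{Dom}\bar\partial_c\cap\operatorname{Dom}\vartheta$ with the space in (H2). So the general case follows by approximation, applying (6) to differences.

*Step 2: $D=\Omega\cap V_j$.* Choose test forms $\phi_l$ with $\phi_l\to\eta$ and $\bar\partial\phi_l\to\bar\partial\eta$. Exhaust $D$ by smoothly bounded pseudoconvex sets $D_l\supset\operatorname{supp}\phi_l$. Let $P_l$ be the orthogonal projection onto $\ker\bar\partial_c$ on $D_l$, and put
$$\eta_l=\phi_l+P_l(\eta-\phi_l).$$
Then $\eta_l\in\operatorname{Dom}\bar\partial_c$ on $D_l$, and there
$$\bar\partial\eta_l=\bar\partial\phi_l,\qquad\vartheta\eta_l=\vartheta\eta,\qquad\|\eta_l-\eta\|\le\|\phi_l-\eta\|.$$

Extend $\eta_l$ and its derivatives by zero. Then $\bar\partial\eta_l\to\bar\partial\eta$ and $\Lambda\partial\eta_l\to\Lambda\partial\eta$ strongly. By Step 1, $\partial\eta_l$ is bounded. Hence $\partial\eta\in L^2$ and $\partial\eta_l\to\partial\eta$ weakly. Formula (5) gives $\limsup Q(d\eta_l-d\eta)\le0$. Since
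$$0\le Q(d\eta_l)=Q(d\eta)+Q(d\eta_l-d\eta)+o(1),$$
we obtain $Q(d\eta)\ge0$.

*Step 3: $D=\Omega$.* Apply Step 2 to each $\chi_j\eta$. Since $\sum\chi_jd\chi_j=0$ and $d\chi_j\wedge d\chi_j=0$, we have $Q(d\eta)=\sum_jQ(d(\chi_j\eta))\ge0$. ∎

**Lemma 6.** *For $q>m$, every $\partial$-closed $L^2$ form $f$ of type $(q,n)$ on $\Omega$ equals $\partial v$ with $\|v\|\le C\varepsilon\|f\|$.*

*Proof.* On $\Omega\cap V_j$, apply the conjugate of (H1) with the bounded weight $|w|^2/\varepsilon^2$, componentwise in a parallel orthonormal frame. This gives $\partial v_j=f$ with $\|v_j\|\le C\varepsilon\|f\|$.

For $v=\sum\chi_j^2v_j$, the error $f-\partial v=-\sum\partial(\chi_j^2)\wedge v_j$ is $\partial$-closed. Its norm is at most $C\varepsilon\|f\|\le\frac12\|f\|$. Iterate and sum. ∎

Let $\mathcal B\subset\ker\bar\partial_c$ be the $L^2$ closure of the forms $\bar\partial v$, where $v$ is a test $(0,r-1)$-form on $\Omega$.

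**Proposition 7.** *For every test $(0,r)$-form $\phi$ on $\Omega$, there is $\eta\in\phi+\mathcal B$ with $\|\partial\eta\|\le C\|\bar\partial\phi\|$.*

*Proof.* The map $\eta\mapsto\eta\wedge\omega^m$ is a constant multiple of the Hodge star. It sends $\mathcal B^\perp=\ker\vartheta$ onto $\ker\partial\subset L^2_{m,n}$, and $\mathcal B$ onto $(\ker\partial)^\perp$.

Let $P$ be the orthogonal projection onto $\ker\partial$ in $L^2_{m+1,n}$. By Lemma 6, taking minimal solutions defines an operator $A:L^2_{m+1,n}\to\mathcal B$ with
$$\partial(Ag\wedge\omega^m)=Pg,\qquad\|A\|\le C\varepsilon.$$
Put $t\eta=(-1)^r\eta\wedge\partial(\omega^m)$, and let $\phi_1$ be the projection of $\phi$ to $\mathcal B^\perp$. Since $\|At\|<1$, the equation $\eta=\phi_1+At\eta$ has a solution.

This solution lies in $\phi+\mathcal B$ and satisfies $\partial(\eta\wedge\omega^m)=Pt\eta$. Therefore
$$\zeta:=\partial\eta\wedge\omega^m=(P-1)t\eta$$
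belongs to $L^2$ and is orthogonal to $\ker\partial$. As $|\zeta|$ is a constant multiple of $|\Lambda\partial\eta|$, Lemma 5 gives $\partial\eta\in L^2$.

Now $\partial\zeta=\pm\partial\eta\wedge\partial(\omega^m)$. By Lemma 6 and the orthogonality of $\zeta$,
$$\|\zeta\|\le C\varepsilon\|\partial\zeta\|\le C'\varepsilon\|\partial\eta\|.$$
Insert this into (6), absorb the last term, and use $\bar\partial\eta=\bar\partial\phi$. ∎

We also need a Stokes formula. Let $\alpha,\eta\in\operatorname{Dom}\bar\partial_c$ be $(0,r)$-forms with $\partial\alpha,\partial\eta\in L^2$. Then, as currents on $W$,
$$d(1_\Omega\,\bar\alpha\wedge\eta)=1_\Omega\big(d\bar\alpha\wedge\eta+(-1)^r\bar\alpha\wedge d\eta\big).\tag{7}$$
For the $\bar\partial$-part, approximate $\eta$ by test forms in the graph norm of $\bar\partial_c$. For the $\partial$-part, approximate $\alpha$ instead.

## 6. Representing and lifting residue currents

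For a unitary flat bundle $L$, write $\mathbb L$ for its sheaf of parallel sections. Sheaf maps below are $\mathbb C$-linear.

A map $e:\mathbb L\to\mathcal R$ is an $L^*$-valued $\bar\partial$-closed current supported on $Y$. Smooth forms and currents compute the same compactly supported Dolbeault cohomology. So $e=\phi+\bar\partial v$, with $\phi$ a test form and $v$ a current compactly supported in $\Omega$. Proposition 7 gives $\alpha\in\phi+\mathcal B$ with $d\alpha=0$.

By construction,
$$\int\Phi\wedge e=\int_\Omega\Phi\wedge\alpha\tag{8}$$
for every smooth, $\bar\partial$-closed, square integrable, $L$-valued $(n,m)$-form $\Phi$ on $\Omega$.

Write $e_a,\alpha_a$ for the components in a local parallel frame of $L$. The forms $\tau_a=i^{r^2}\bar\alpha_a$ are closed holomorphic $r$-forms.

**Lemma 8.** *Suppose $e$ is injective. There is a parallel positive definite Hermitian form $h$ on $L$ with the following properties.*

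*(a) For every closed $L\otimes\bar L$-valued $2m$-form $\Xi$ on $W$,*
$$\int_\Omega\sum\tau_b\wedge\alpha_a\wedge\Xi_{ab}=\int_Y\sum h_{ab}\Xi_{ab}.$$
*Moreover, $\|\alpha\|^2\le C\operatorname{tr}h$ with $C$ independent of $\Omega$.*

*(b) In each of the fixed charts, $(e_a)_z(\tau_b)=h_{ab}$. In particular, the functionals $(e_a)_z$ are linearly independent at every $z$.*

*(c) If $L'$ is unitary flat and $e':\mathbb L'\to\mathcal R$ is any map, then $\tau_b\wedge\partial e'_a=0$ for all $a,b$.*

*Proof.* (a) By (7), $1_\Omega\tau_b\wedge\alpha_a$ are the components of a closed current with compact support. Its push-forward by $p$ is a closed current of degree zero, hence a parallel Hermitian form $h$. The formula follows because $\Xi-p^*(\Xi|_Y)$ is exact.

Let $K\subset L$ be a parallel subbundle. Take $\Xi$ to be $\tilde\omega^m$ times the orthogonal projection onto $K$. Since $\tilde\omega=\omega+O(\varepsilon)$, we get $\|\alpha|_K\|^2\le C\operatorname{tr}(h|_K)$.

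If $K$ were an eigenbundle of $h$ with eigenvalue $\le0$, then $\alpha|_K=0$. Use (8) with $\Phi=w^\gamma dw\wedge\pi^*\psi$, where $\psi$ is a test form of top degree on $U$. By (2) this gives $e|_K=0$, contradicting injectivity. So $h>0$.

(b) Apply (a) with the single nonzero entry $\Xi_{ab}=\pi^*\psi$. Then use (8) and (2).

(c) Let $\alpha'$ represent $e'$ as above. Put $\Gamma=g\wedge\pi^*\psi$, where $g$ is a polynomial holomorphic $(m-1)$-form and $\psi$ is a test $(0,m)$-form on $U$. Then $\bar\partial\Gamma=0$, so (8) applies to $\tau_b\wedge\partial\Gamma$. Together with (7), this gives
$$\int\tau_b\wedge\partial e'_a\wedge\Gamma=\pm\int\tau_b\wedge\partial\Gamma\wedge e'_a=\pm\int_\Omega\tau_b\wedge\alpha'_a\wedge d\Gamma=0.$$
By (1), $\tau_b\wedge\partial e'_a$ is a finite sum of coordinate $(r+1,0)$-forms times currents $c(z)e^\gamma$. Taking $g$ to be $w^\gamma$ times the complementary coordinate form shows that each coefficient $c$ vanishes. ∎

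Call a subsheaf $\mathcal S\subset\mathcal R$ *split* if it has a filtration $0=\mathcal S_0\subset\dots\subset\mathcal S_t=\mathcal S$ such that:

- $\mathcal S_j/\mathcal S_{j-1}\cong\mathcal O_Y(L_j)$ with $L_j$ unitary flat;
- each inclusion $\mathbb L_j\subset\mathcal O_Y(L_j)$ lifts to a map $\mathbb L_j\to\mathcal S_j$.

**Proposition 9.** *If $\mathcal S$ is split and $F$ is unitary flat, then every map $\mathbb F\to\mathcal R/\mathcal S$ lifts to $\mathcal R$.*

*Proof.* It suffices to show that $H^1(Y,\mathcal S\otimes\mathbb F^*)\to H^1(Y,\mathcal R\otimes\mathbb F^*)$ is injective.

Put $L=\bigoplus L_j$. The given lifts define an injective map $e:\mathbb L\to\mathcal S$. By Hodge theory on $Y$, every class in $H^1(Y,\mathcal O(L_j\otimes F^*))$ has a $d$-closed representative of type $(0,1)$. Descending the filtration, we can write every class in $H^1(Y,\mathcal S\otimes\mathbb F^*)$ as $e_*[\beta]$. Here $\beta$ is a closed $L\otimes F^*$-valued $(0,1)$-form and $[\beta]$ is its de Rham class.

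Suppose $e_*[\beta]$ vanishes in $H^1(Y,\mathcal R\otimes\mathbb F^*)$ but $\beta\ne0$. Replace $L$ by the smallest parallel subbundle for which $\beta$ takes values in $L\otimes F^*$. For a nonzero parallel semipositive form $h$ on $L$, minimality gives $\int_Y|\beta|_h^2>0$. By compactness there is $c>0$ such that, for all such $h$,
$$\int_Y|\beta|_h^2\ge c\operatorname{tr}h.\tag{9}$$

Take $\Omega$, $\alpha$ and $h$ as in Lemma 8. Constants may now depend on $\beta$, but not on $\Omega$. Decompose $\theta=p^*\beta$ as $\theta'+\theta''$, of types $(1,0)$ and $(0,1)$. Then $\bar\partial\theta''=0$. Also $|\theta'|\le C\varepsilon$ on $\Omega$, because $dp$ is complex linear along $Y$. Put
$$\xi'=\theta'\wedge\alpha,\qquad\xi''=\theta''\wedge\alpha,\qquad\xi=\xi'+\xi''.$$
Lemma 8(a), with $\Xi_{ab}=i\bar\theta_b\wedge\theta_a\wedge\Psi$, gives
$$Q(\xi)=\int_Y|\beta|_h^2.\tag{10}$$

We now bound $Q(\xi)$ from above. On a fine cover of $Y$ write $\beta=dg_j$. By assumption, $e(g_l-g_j)=E_l-E_j$ for local sections $E_j$ of $\mathcal R\otimes\mathbb F^*$. The currents $(p^*g_j)\cdot e-E_j$ therefore glue to a current $E$ supported on $Y$, with $\bar\partial E=\theta''\wedge e$.

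Recall that $e=\phi+\bar\partial v$. Thus $\theta''\wedge\phi=\bar\partial(E+\theta''\wedge v)$, and so this smooth form is $\bar\partial$ of a test form on $\Omega$. Since $\alpha\in\phi+\mathcal B$, there are test forms $\phi_l$ with $\bar\partial\phi_l\to\xi''$ in $L^2$. Proposition 7 gives $\eta_l\in\operatorname{Dom}\bar\partial_c$ with
$$\bar\partial\eta_l\to\xi'',\qquad\limsup\|\partial\eta_l\|\le C\|\alpha\|.$$

The form $\bar\theta\wedge\Psi$ is closed, so (7) gives $Q(d\eta_l,\xi)=0$. Hence
$$Q(\xi)=\lim_lQ(\xi'-\partial\eta_l,\ \xi'+\xi'').$$
The first argument has type $(1,r)$, and $\|\xi'\|\le C\varepsilon\|\alpha\|$. By (5) and Lemma 8(a),
$$Q(\xi)\le C\varepsilon\|\alpha\|^2\le C'\varepsilon\operatorname{tr}h.$$
By (P) we may choose $\Omega$ with $C'\varepsilon<c$. Since $h>0$, this contradicts (9) and (10). ∎

## 7. Proof of part 3

**Step 1: $N$ is unitary flat.** By Proposition 4, $G_0$ is unitary flat, so $\mathcal R_0$ is split.

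Consider holomorphic subbundles $G'\subset G_1$ that have a unitary flat structure for which $\mathbb G'\to\mathcal O(G_1)$ lifts to $\mathcal R_1$. Choose one of maximal rank, possibly zero. Its preimage $\mathcal S\subset\mathcal R_1$ is split.

Suppose $G'\ne G_1$. Proposition 4 gives a nonzero map $F\to G_1/G'$ with $F$ unitary flat, and we may take $F$ irreducible. The kernel of $\mathbb F\to\mathcal O(G_1/G')=\mathcal R_1/\mathcal S$ is a local subsystem by the identity theorem, so it is zero. By Proposition 9 this map lifts, and we obtain an injective map
$$\mathbb G_0\oplus\mathbb G'\oplus\mathbb F\to\mathcal R_1.$$
By Lemma 8(b), the images of a frame are independent at every point. Their symbols therefore embed $G'\oplus F$ as a subbundle of $G_1$, contradicting maximality.

Thus $G_1$ is unitary flat, and so is $N=G_1\otimes G_0^*$.

**Step 2: lifts of all orders.** Give each $G_k$ the flat structure induced by that of $N$. By Proposition 9 and induction, every $\mathcal R_k$ is split, and every inclusion $\mathbb G_k\subset\mathcal O(G_k)$ lifts to $\mathcal R_k$. Fix such lifts.

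**Step 3: the linearizing functions.** Fix one small $\Omega$, and apply Lemma 8 to the lift $e:\mathbb G_0\oplus\mathbb G_1\to\mathcal R_1$. Choose local parallel $h$-orthonormal frames, indexed by $0,\dots,r$, whose first vector lies in $G_0$. The resulting tuples $(\tau_0,\dots,\tau_r)$ of holomorphic $r$-forms differ by constant matrices in $U(1)\times U(r)$.

In a chart, let $f_a$ be the coefficient of $dw$ in $\tau_a$. By Lemma 8(b) and (∗), the functions $u_a=f_a/f_0$, for $1\le a\le r$, form a submersion defining $Y$. We claim that
$$\tau_a=u_a\tau_0\tag{11}$$
as forms on $X$ near $Y$. This makes $u$ independent of the chart. Its transition matrices are then constant and unitary, which is (L).

To prove (11), put $\tau=\tau_a-u_a\tau_0$. This form vanishes on the fibers of $\pi$. Near a given point of $Y$, replace $w$ by $M(z)w$, with $M$ an invertible holomorphic matrix, so that the vectors $\partial/\partial w_j$ give a parallel frame of $N$. By Step 2 and Lemma 8(c), for every $\gamma$ there is $R_\gamma\in\mathcal R_{|\gamma|-1}$ (with $R_0=0$) such that
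$$\tau\wedge\partial(e^\gamma+R_\gamma)=0.\tag{12}$$

Assign weight $0$ to $z_j$ and $dz_j$, weight $1$ to $w_j$ and $dw_j$, and weight $-|\gamma|$ to $e^\gamma$. By (1), multiplication adds weights and $\partial$ preserves them.

Suppose $\tau\ne0$, and let $\sigma$ be the nonzero part of lowest weight in its Taylor expansion in $w$. The lowest-weight part of (12) reads $\sigma\wedge\partial e^\gamma=0$, for all $\gamma$. Since
$$dw_j\wedge e^\gamma=\gamma_j\,\partial e^{\gamma-1_j}-w_j\,\partial e^\gamma,$$
we get $\sigma\wedge dw_j\wedge e^\gamma=0$ for all $j$ and $\gamma$.

A holomorphic function annihilating every $e^\gamma$ is zero. Hence $\sigma\wedge dw_j=0$ for all $j$, so the $r$-form $\sigma$ is a multiple of $dw$. Its coefficient is zero because $\tau$ vanishes on the fibers. This contradiction proves (11) and completes the proof of the Theorem. ∎

## 8. Proof of Corollary B

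Suppose (L) holds. Compose $-\log|u|^2$ with a smooth convex nondecreasing function that is constant below a large threshold and has slope one near $+\infty$. The result extends by a constant to $X\setminus Y$ and defines a smooth semipositive metric on $\mathcal O_X(Y)$. This direction is standard.

Conversely, let $\mathcal O_X(Y)$ have a smooth metric with Chern form $\Theta\ge0$. Since $\deg N=0$, we have $\Theta|_Y=0$. Let $s$ be the canonical section and put $\psi=-\log|s|^2$, so that $dd^c\psi=\Theta-[Y]$. For large $t$, the sets $\Omega_t=W\cap\{\psi>t\}$ form a basis of smoothly bounded neighborhoods of $Y$.

We follow Koike's argument for Levi-flatness [K2], using the closed form $\Psi$ of Section 5, whose construction does not need (P). Stokes' theorem gives
$$0\le\int_{\Omega_t}\Theta^2\wedge\Psi=\int_{\partial\Omega_t}d^c\psi\wedge\Theta\wedge\Psi.$$
Since $\psi$ decreases outward, the boundary integrand has the sign of $-d\psi\wedge d^c\psi\wedge\Theta\wedge\Psi\le0$. It therefore vanishes identically.

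By strict positivity of $\Psi^{m-1,m-1}$, the form $\Theta$ vanishes on the complex tangent spaces of $\partial\Omega_t$. So $\partial\Omega_t$ is Levi-flat and (P) holds. Part 3 of the Theorem gives (L). ∎
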